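\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\df}{\mathfrak d}
\newcommand{\qf}{\mathfrak q}
\newcommand{\tf}{\mathfrak t}
\newcommand{\gf}{\mathfrak g}
\newcommand{\ef}{\mathfrak e}
\newcommand{\UI}{U_{\mathrm I}}
\newcommand{\UII}{U_{\mathrm{II}}}
\newcommand{\de}{\,\mathrm d}
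\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Finite-time singularities of strained films]{Finite-time singularities in the evolution of strained thin films by evaporation and condensation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thin films, evaporation, condensation, Asaro--Tiller--Grinfeld instability, finite-time blow-up, Griffith criterion, monotonicity formula}

\begin{document}

\begin{abstract}
We consider an epitaxially strained film evolving on a flat rigid substrate by evaporation and condensation. The surface tension and the linear elastic material are isotropic, and there is no curvature regularization. We prove that, for every nonzero mismatch and every sufficiently large period, there are analytic initial profiles whose evolution becomes singular in finite time, at positive distance from the substrate. In the planar model both the curvature and the stress blow up. Finite-time breakdown also holds in three dimensions with biaxial mismatch. The singularity occurs for all symmetric smooth profiles close to a crack loaded slightly above the Griffith threshold.
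\end{abstract}

\maketitle

\section{Introduction}

A film whose lattice does not match that of its substrate stores elastic energy, and it can release part of this energy by corrugating its free surface. This is the stress driven instability of Asaro, Tiller, and Grinfeld \cite{AT,Gr}. When mass is transported by \emph{evaporation and condensation} \cite{Mul} and the surface tension is isotropic, the film profile $\Gamma$ obeys
\begin{equation}\label{law0}
V=W(Eu)-k\qquad\text{on }\Gamma .
\end{equation}
Here $V$ is the speed at which the film recedes, $k$ is the curvature, positive at the bottom of a groove, and $W(Eu)$ is the energy density of the elastic equilibrium $u$. At a sharp groove with root radius $\rho$ both terms are of order $1/\rho$. Scaling therefore does not decide whether surface tension keeps the profile smooth.

The main result of this paper is that it does not: \emph{solutions of \eqref{law0} with analytic initial data can develop unbounded curvature and unbounded stress in finite time} (Theorems \ref{main} and \ref{main2}). Elasticity is the cause, since without it every periodic graph evolves smoothly for all times \cite{EH}.

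Finite-time singularities of stressed surfaces have been predicted since the 1990s. The evidence consists of simulations for various transport mechanisms \cite{KM,SM,YS}, computations within the family of cycloids \cite{CG}, and formal arguments against the steady growth of a groove \cite{SHB}. In the static theory, cusps and vertical cracks are allowed by the relaxed energy and by the regularity results for its minimizers \cite{BC,FFLM1}.

The rigorous evolution theory concerns short times or neighborhoods of stable equilibria. With a curvature regularization added to the energy, short-time existence for evaporation and condensation was proved by Piovano \cite{P} in two dimensions and by Piovano and Sapio \cite{PS} in three. The corresponding results for surface diffusion are due to Fonseca, Fusco, Leoni, and Morini \cite{FFLM2,FFLM3}. Fusco, Julin, and Morini \cite{FJM1,FJM2} obtained local well-posedness and asymptotic stability for surface diffusion without regularization. The starting point of the present work is the expectation, expressed in \cite{PS}, that regular profiles should not persist for all times because cracks may develop. The regularization in \cite{PS} serves to treat non-convex surface tensions and is not needed in the isotropic case. We confirm the loss of regularity for the system of \cite{PS} with isotropic energies and with the regularization removed. We know of no earlier proof of a singularity for \eqref{law0} that is caused by elasticity.

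Our initial profiles are symmetric and already contain a deep, narrow groove. The proof is by contradiction and does not determine the shape of the singularity. In three dimensions, a mismatch along the groove adds a positive constant to the right-hand side of \eqref{law0}. In that case we prove that the smooth solution ceases to exist, but we do not exclude that this happens by the pinching of a piece of film.

\subsection{Organization of the paper and description of the method}
Section \ref{sec2} fixes the notation, and Section \ref{sec3} contains the model and the statements. We start near a crack whose energy release rate is $2+\delta$, where $2$ is the cost of the two crack faces and $\delta>0$ is small. The groove is then forced to advance, but it can dissipate only $O(\delta)$ per unit length. We show that this is too little to keep its tip open.

In Section \ref{sec4} we bound the curvature by the dissipation away from the axis of the groove. The main tool is the monotonicity formula for the Airy function found by Labourie, Lemenant, and Nahon \cite{LLN} in their study of Griffith minimizers. In Section \ref{sec5} a comparison with parabolic notches excludes stationary grooves of finite energy. This leads to estimates at a fixed time that require no information on the fine shape of the tip (Proposition \ref{slice}). In Section \ref{sec6} we insert them in a height and tilt estimate of the type used by Brakke \cite{Br}, and we iterate over all scales around a suitable point ahead of the tip. The groove must reach this point, and on arrival it must be thin at every scale, which is impossible for a smooth curve. Standard auxiliary results are collected in Section \ref{sec7}.

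\section{Notation}\label{sec2}

Points of the plane are $z=(x,y)$, where $x$ is the \emph{depth} and $y$ is the coordinate along the substrate. The coordinate vectors are $\mathbf e_1,\mathbf e_2$. The \emph{axis} is $\{y=0\}$, and \emph{even} means invariant under $y\mapsto-y$. We write $S:=(-\infty,0]\times\{0\}$, and $d_H$ is the Hausdorff distance. Integrals over curves are taken with respect to $\Ha$. The letters $c,C$ denote positive universal constants, unless a dependence is indicated. We use the norms
\[
\|U\|_{z,\rho}^2:=\sum_{j=0}^2\rho^{2j-5}\int_{B_\rho(z)}|D^jU|^2 ,
\]
which are adapted to the rescaling $U\mapsto\rho^{-3/2}U(z+\rho\,\cdot)$. Functions are always rescaled in this way. In polar coordinates with $|\varphi|\le\pi$, the two \emph{crack-tip fields} are
\[
\UI:=\frac{r^{3/2}}{\sqrt{2\pi}}\Big(\cos\frac\varphi2+\frac13\cos\frac{3\varphi}2\Big),\qquad
\UII:=\frac{r^{3/2}}{\sqrt{2\pi}}\Big(\sin\frac\varphi2+\sin\frac{3\varphi}2\Big).
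\]
They are biharmonic outside $S$ and vanish on $S$ together with their gradients. Since $\UI=\frac{4}{3\sqrt{2\pi}}(\operatorname{Re}\sqrt z)^3$, we have
\begin{equation}\label{cubic}
|D^j\UI(z)|\le C\dist(z,S)^{3-j}|z|^{-3/2},\qquad j=0,1,2.
\end{equation}

\section{Mathematical setting and main results}\label{sec3}

\subsection{The variational model}
Let $y\in\R/\ell\mathbb Z$, represented in $[-\ell/2,\ell/2]$, and let the substrate occupy $\{x\ge\bar x\}$. A \emph{profile} is a smooth embedded closed curve $\Gamma\subset\{x<\bar x\}$ that winds once around the cylinder. The film is the open region $\Omega$ between $\Gamma$ and the substrate, and the vapor is $A:=\{x<\bar x\}\setminus\Omega$. A film of thickness $h(y)>0$ corresponds to $\Gamma=\{x=\bar x-h(y)\}$, but profiles need not be graphs. We denote by $n=(n_1,n_2)$ the unit normal pointing into the film, and we set $k:=\dv_\Gamma n$.

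Let $W(E):=\mu|E|^2+\frac\lambda2(\operatorname{tr}E)^2$ with $\mu>0$ and $\lambda+\mu>0$, and let $e_0\ne0$ be the mismatch. The \emph{elastic equilibrium} $u$ minimizes $\int_\Omega W(Eu)$, where $Eu$ is the symmetric gradient, among the maps for which $u-e_0y\,\mathbf e_2$ is periodic and vanishes on $\{x=\bar x\}$. We call the minimum $\E(A)$, and we write simply $W$ for the trace of $W(Eu)$ on $\Gamma$. For a constant $c_0\ge0$ the total energy is
\[
\F(\Gamma):=\Ha(\Gamma)+\E(A)+c_0|\Omega|.
\]
The planar model has $c_0=0$. Positive values arise from three-dimensional films.

\begin{definition}[Regular solution]
A \emph{regular solution} is a smooth family of profiles $(\Gamma_t)_{0\le t<T}$ whose velocity in the direction $n$ is
\begin{equation}\label{law}
V=W-k+c_0 .
\end{equation}
\end{definition}

Every profile generates a unique maximal regular solution (Lemma \ref{lwp}). Even data give even solutions, and
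\begin{equation}\label{diss}
\frac{\mathrm d}{\mathrm dt}\F(\Gamma_t)=-\int_{\Gamma_t}V^2 .
\end{equation}

The stress, extended by zero to $A$, is divergence free. We write it as $\sqrt{Y}\operatorname{cof}D^2U$, where $Y:=4\mu(\lambda+\mu)/(\lambda+2\mu)$. As $A$ is connected, the \emph{Airy function} $U\in H^2$ can be normalized so that
\begin{equation}\label{airy}
U=\nabla U=0\ \text{ on }A,\qquad \Delta^2U=0\ \text{ in }\Omega,\qquad W=\tfrac12(\Delta U)^2\ \text{ on }\Gamma .
\end{equation}
Let $H_A$ be the closure in $H^2(\{x<\bar x\})$ of the smooth functions vanishing near $A$, and let $W^*$ be the convex conjugate of $W$. By duality,
\[
\E(A)=I(U)=\max_{H_A}I,\qquad I(U'):=\int\big(\sqrt Ye_0\,\partial_x^2U'-W^*(\sqrt Y\operatorname{cof}D^2U')\big).
\]
In particular $\E$ decreases when $A$ grows. Since the Hessian determinant is a null Lagrangian,
\begin{equation}\label{dual}
I(U')=\E(A)-\frac12\int(\Delta(U-U'))^2\quad\text{if $U'\in H_A$ and $U'=U$ near the substrate.}
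\end{equation}
Finally, let $X$ be a smooth vector field with compact support in $\{x<\bar x\}$. Multiplying $\Delta^2U=0$ by $X\cdot\nabla U$ gives the Rellich identity
\begin{equation}\label{rellich}
\int_\Gamma W\,X\cdot n=\J(U,X):=\int\Big(\tfrac12(\Delta U)^2\dv X-2\Delta U\,DX:D^2U-\Delta U\,\Delta X\cdot\nabla U\Big).
\end{equation}

\subsection{Cracked configurations}

\begin{definition}[Cracked configuration]
Let $\bar x>0$, and let $\gamma_*\subset\{0\le y\le\ell/2\}$ be a smooth embedded arc along which $x$ is nondecreasing. Assume that $\gamma_*$ starts on $\{y=\ell/2\}$ with $x$ locally constant, is a graph over $0<y\le\ell/2$, and ends with a segment $[-a,0]\times\{0\}$, where $a>0$. The union $\Gamma_*$ of $\gamma_*$ and its mirror image is called a \emph{cracked configuration}.
\end{definition}

The corresponding vapor region $A_*$ includes the crack, and we set $\F_*:=2\Ha(\gamma_*)+\E(A_*)+c_0|\Omega_*|$. For $-a<s<\bar x$, let $A^s$ be obtained by moving the crack tip to $(s,0)$, and let $U^s$ be its Airy function. By Lemma \ref{tip}, the leading term of $U^s$ at the tip is $K(s)\UI(\cdot-s\mathbf e_1)$, and
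\begin{equation}\label{irwin}
\frac{\mathrm d}{\mathrm ds}\E(A^s)=-K(s)^2 .
\end{equation}
The Griffith threshold is thus $K^2=2$. Changing the sign of $e_0$ if necessary, we assume $K(0)\ge0$.

\subsection{Main results}

\begin{theorem}[Finite-time singularity]\label{main}
There is a universal $\delta_0>0$ with the following property. Let $c_0\ge0$, and let $\Gamma_*$ be a cracked configuration with $2<K(0)^2<2+\delta_0$. For every $\sigma>0$ there is $\eta>0$ such that, if $\Gamma_0$ is an even profile with
\begin{equation}\label{data}
d_H(\Gamma_0,\Gamma_*)<\eta,\qquad\Ha(\Gamma_0)<2\Ha(\gamma_*)+\eta,
\end{equation}
then the maximal regular solution starting from $\Gamma_0$ has lifespan $T<\sigma$, and $d_H(\Gamma_t,\Gamma_*)<\sigma$ for all $t<T$. If $c_0=0$, then
\begin{equation}\label{blowup}
\limsup_{t\nearrow T}\max_{\Gamma_t}|k|=\limsup_{t\nearrow T}\max_{\Gamma_t}W=\infty .
\end{equation}
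\end{theorem}

Condition \eqref{data} is open in the $C^1$ topology of even profiles. In the next statement, the \emph{three-dimensional problem} is that of \cite{PS} with isotropic energies and without regularization. It is \eqref{law0} for a doubly periodic surface, where $k$ is the sum of the principal curvatures and the substrate imposes strains $e_0^1,e_0^2$ in its two coordinate directions.

\begin{theorem}[Every mismatch, in two and three dimensions]\label{main2}
\leavevmode
\begin{enumerate}
\item Let $c_0=0$ and $e_0\ne0$. For every sufficiently large $\ell$ there is an analytic $\ell$-periodic thickness $h_0>0$ whose maximal regular solution has finite lifespan, stays at positive distance from the substrate, and satisfies \eqref{blowup}.
\item Let $\mu>0$, $\lambda\ge0$, and $e_0^1,e_0^2>0$. For every sufficiently large $\ell$ there is an analytic $h_0>0$ on $\R^2/\ell\mathbb Z^2$ for which the maximal smooth embedded solution of the three-dimensional problem has finite lifespan and stays at positive distance from the substrate. On the maximal interval on which it is a smooth graph, the $W^{2,p}$ norm of the thickness is unbounded for every $p>1$.
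\end{enumerate}
\end{theorem}

\section{Monotonicity formula and curvature estimates}\label{sec4}

In this section and the next one time plays no role. We consider a profile $\Gamma$ and its Airy function $U$, possibly after a rigid motion and a rescaling. All balls are embedded in the cylinder and avoid the substrate. We set
\[
f:=W-k .
\]

Given a center $z$, write $U=r^{3/2}v(s,\varphi)$ with $s=\log r$, and define
\[
\qf(v):=\int_{-\pi}^\pi\Big(v_{\varphi\varphi}^2-\frac52v_\varphi^2+\frac9{16}v^2\Big),\qquad
\df:=\frac32\Big(\qf(v)+\int_{-\pi}^\pi\Big(v_{ss}^2+\frac12v_s^2+2v_{s\varphi}^2\Big)\Big).
\]
If the circle of radius $r$ meets $A$, then $v$ has a double zero, say at $\varphi=\pm\pi$. Its antiperiodic extension is then in $H^2_{\rm loc}$, with frequencies $m\in\mathbb Z+\frac12$. On these the symbol $(m^2-\frac14)(m^2-\frac94)$ of $\qf$ is nonnegative. Hence $\qf(v)\ge0$, with equality only for combinations of the angular parts of $\UI$ and $\UII$.

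The next lemma is an averaged form of the monotonicity formula in \cite[Section 3]{LLN}. We include a derivation because we need a version that is continuous under weak convergence in $H^2$.

\begin{lemma}\label{mono}
There is a quantity $\Theta(z,\rho)$, invariant under rigid motions and rescaling, with the following properties.
\begin{enumerate}
\item It is the integral over $B_\rho(z)\setminus B_{\rho/2}(z)$ of a quadratic form in $(U,\nabla U)$ with smooth coefficients. For $K_1\UI+K_2\UII$ and $z=0$ it equals $K_1^2+3K_2^2$.
\item If $\rho<R$ and the circles about $z$ with radii in $(\rho/2,R)$ meet $A$, then $\Theta(z,\rho)\le\Theta(z,R)$. If also $\rho\le R/2$, then
\[
\int_\rho^{R/2}\df\,\frac{\mathrm dr}r\le\Theta(z,R)-\Theta(z,\rho)\le\int_{\rho/2}^R\df\,\frac{\mathrm dr}r .
\]
\item If $z\in A$, then $\|U\|_{z,\rho}^2\le C\Theta(z,R)$ for all $\rho\le R/4$.
\item Suppose that $0\in A_j$, that $R_j\to\infty$, and that $\Theta_j(0,R_j)$ and $\Theta_j(0,1/R_j)$ have the same limit $m\in(0,\infty)$. Up to a subsequence and a rotation, $U_j\to K_1\UI+K_2\UII$ in $C^1_{\rm loc}(\R^2)$ and in $H^2_{\rm loc}(\R^2\setminus\{0\})$, with $K_1^2+3K_2^2=m$. The limit and its gradient vanish together exactly on $S$, and $S$ contains all limit points of the sets $A_j$.
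\end{enumerate}
\end{lemma}

\begin{proof}
For $\chi\in C_c^\infty$, the function $\chi(s)U/r$ is an admissible test function in \eqref{airy}. It gives the weak form of $\iint\chi\,v\,\mathcal Lv=0$, where
\[
\mathcal L=(\partial_s^2+\partial_s-\tfrac34)^2+(2\partial_s^2+2\partial_s+\tfrac52)\partial_\varphi^2+\partial_\varphi^4 .
\]
Let $\mathsf a,\mathsf b,\mathsf c$ be the integrals in $\varphi$ of $v^2,v_s^2,v_\varphi^2$. For smooth $v$,
\[
\int vv_{ss}=\tfrac12\mathsf a''-\mathsf b,\quad\int vv_{sss}=\tfrac12\mathsf a'''-\tfrac32\mathsf b',\quad\int vv_{ssss}=\tfrac12\mathsf a''''-2\mathsf b''+\int v_{ss}^2 .
\]
By density in $H^2$ we obtain $\frac32N'=\df$ in the sense of distributions, where
\[
N:=\mathsf c+\tfrac34\mathsf a+\mathsf c'+\tfrac14\mathsf a'-\mathsf a''-\tfrac12\mathsf a'''+3\mathsf b+2\mathsf b' .
\]
Fix $g\in C_c^\infty(-\log2,0)$ with $\int g^4=1$, and set $\Theta(z,\rho):=\frac32\int N(s)g^4(s-\log\rho)\de s$. Moving the derivatives onto $g^4$ gives (i), and (ii) is immediate.

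If $z\in A$, every circle about $z$ meets $A$. Also $\Theta(z,0+)=0$, because $D^2U$ is bounded. Hence $\int_0^{R/2}\df\de r/r\le\Theta(z,R)$. In the definition of $\Theta$, integrate by parts until $\mathsf a''$ and $\mathsf a'''$ are replaced by $\mathsf a'$. Since $|(g^4)'|+|(g^4)''|\le Cg^2$, Young's inequality yields
\[
\int(\mathsf a+\mathsf c)g^4(s-\log\rho)\de s\le C\Theta(z,\rho)+C\int_{\rho/2}^\rho\df\,\frac{\mathrm dr}r\le C\Theta(z,R)\qquad(\rho\le R/2).
\]
The remaining derivatives of $v$ up to order two are controlled by $\df+\mathsf c$. Summing over annuli proves (iii).

Applied at all centers in $A$ and combined with interior estimates, (iii) bounds $U$ locally in $C^{1,1/2}$. In (iv) we may therefore assume convergence in $C^1_{\rm loc}$ and weakly in $H^2_{\rm loc}$. Since $\df_j\to0$ in $L^1_{\rm loc}$, the limit $v$ does not depend on $s$ and satisfies $\qf(v)\le0$. It has a double zero, so it has the stated form, and $\qf(v)=0$. The convergence of $\df_j$ to zero now gives convergence of the norms of the second derivatives, hence strong convergence. A second double zero would split $v$ into two elements of the kernel of $\qf$ with disjoint supports. This is impossible by analyticity.
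\end{proof}

The next estimate is a form of Saint-Venant's principle. It needs no bound on the number of arcs of $\Gamma$ or on their mutual distance.

\begin{lemma}\label{sv}
There are universal $\gamma_0,\sigma_0>0$ such that the following holds. Suppose that $\rho\int_{\Gamma\cap B_\rho}k^2\le\gamma_0$, and let $\mathsf E:=\rho^{-1}\int_{B_\rho}|D^2U|^2$. Then
\[
\int_{\Gamma\cap B_{\sigma_0\rho}}W\le C\mathsf E,\qquad\sup_{\Gamma\cap B_{\sigma_0\rho}}W\le C\mathsf E/\rho .
\]
If an open segment of length $d$ in $\Omega$ joins $z\in\Gamma\cap B_{\sigma_0\rho}$ to another point of $\Gamma$, and makes an angle at most $\pi/4$ with $n(z)$, then $W(z)\le C\mathsf Ed/\rho^2$.
\end{lemma}

\begin{proof}
Let $\rho=1$, fix a small $\eps>0$, and let $Q$ be a square of side $100\sigma_0$ centered at the origin. Every point of $\Gamma\cap Q$ is the midpoint of an arc of unit length on which the tangent turns by at most $\sqrt{\gamma_0}$. These arcs do not cross. If $\sigma_0,\gamma_0$ are small, then after a rotation $\Gamma\cap Q$ lies in disjoint graphs over the $x$-axis, with slopes at most $\eps$ and uniformly bounded $C^{1,1/2}$ norms. They divide $\Omega\cap Q$ into layers.

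Let $z\in\Gamma\cap B_{\sigma_0}$, let $\Omega'$ be the adjacent layer, and let $d$ be the minimum of $\sigma_0$ and the thickness of $\Omega'$ at $z$. Let $e(s)$ be the integral of $|D^2U|^2$ over $\Omega'\cap\{|x-x(z)|<s\}$. Lemma \ref{schauder} gives $W(z)\le Cd^{-2}e(d)$. If $d/\eps\le s\le\sigma_0$, this part of the layer has thickness at most $3\eps s$. The Caccioppoli inequality, with a cut-off depending on $x$, and the Poincar\'e inequality across the layer give
\[
e(s/2)\le C\eps^2e(s)\le e(s)/8
\]
for a universal choice of $\eps$. Thus $e(d)\le Cd^3e(\sigma_0)$, and $W(z)\le Cd\int_{\Omega'}|D^2U|^2$. All the assertions follow, the first one by summing over the layers.
\end{proof}

We now classify the limits in which $f$ disappears.

\begin{lemma}\label{limit}
Let $0\in\Gamma_j$, $R_j\to\infty$, and $\limsup_j\Theta_j(0,R_j)\le\Theta_*<4$. Suppose that for every $R$
\[
\limsup_j\int_{\Gamma_j\cap B_R}k_j^2<\infty,\qquad\int_{\Gamma_j\cap B_R}f_j^2\to0,
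\]
and that $\liminf_j\|U_j\|_{0,R}>0$ for some $R$. Then $\Theta_*\ge2$. Moreover, a subsequence of $\Gamma_j$ converges in $C^1_{\rm loc}$, with multiplicity one, to the smooth boundary of a convex set $B$ whose recession cone is a half-line. The limit $U$ of $U_j$ vanishes on $B$, is biharmonic outside $B$, and satisfies $k=\frac12(\Delta U)^2$ on $\partial B$.
\end{lemma}

\begin{proof}
By Lemma \ref{mono} we may assume that $U_j\rightharpoonup U$ in $H^2_{\rm loc}$ and that $A_j\to A_\infty$ locally in the Hausdorff sense. The number $m:=\lim_{R\to\infty}\lim_j\Theta_j(0,R)$ belongs to $(0,\Theta_*]$.

Parametrize $\Gamma_j$ by arclength from any bounded sequence of its points. A subsequence converges in $C^1_{\rm loc}(\R)$ to a complete curve in $A_\infty$, which we call a limit curve. Since $k_j\ge-f_j$, its tangent angle is monotone. It does not cross itself, and its curvature is square integrable over every bounded region, counting multiplicity. Hence neither of its ends is bounded. A locally convex curve without crossings that turns by more than $\pi$ traps one of its ends in a bounded region. Each limit curve therefore turns by at most $\pi$ and bounds a convex set.

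If $\rho_i\to\infty$, and $j_i\to\infty$ fast enough, Lemma \ref{mono}(iv) applies to $U_{j_i}$ rescaled by $\rho_i$. The resulting half-line contains the asymptotic directions of both ends of every limit curve. It is thus independent of the sequences, and we rotate it onto $S$. Every limit curve then turns by exactly $\pi$, and satisfies $n_1\ge0$ and $\int kn_1=2$.

Let $\chi\ge0$ be a cut-off equal to $1$ near the origin. By \eqref{rellich}, the strong convergence in Lemma \ref{mono}(iv), and Lemma \ref{tip}(ii),
\begin{equation}\label{count}
\limsup_{R\to\infty}\limsup_j\int_{\Gamma_j}W_j\,n_1\,\chi(z/R)\le m ,
\end{equation}
because $K_1^2+K_2^2\le K_1^2+3K_2^2$. For fixed $R$, the negative part of $n_1$ tends to zero uniformly on the support of $\chi(\cdot/R)$, and the integral of $W_j$ there is bounded by Lemma \ref{sv}. Consequently the limit curve through $0$ contributes at least $2$ to \eqref{count}, and $\Theta_*\ge2$. A bounded sequence of points of $\Gamma_j$ at diverging intrinsic distance from $0$ would contribute another $2$, contradicting $\Theta_*<4$. So there is one limit curve, with multiplicity one. By Lemma \ref{schauder} we can pass to the limit in $k_j=W_j-f_j$. Smoothness follows by bootstrapping.
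\end{proof}

Below the Griffith threshold the curvature is therefore controlled by $f$.

\begin{lemma}\label{subcrit}
Let $\Theta_*<2$ and $0<\rho_1\le1$. If $\Theta(z,\rho_1)\le\Theta_*$ for all $z\in\Gamma\cap B_1$, then
\[
\int_{\Gamma\cap B_{1/4}}k^2\le C(\Theta_*,\rho_1)\Big(1+\int_{\Gamma\cap B_1}f^2\Big).
\]
\end{lemma}

\begin{proof}
Let $M$ be large and $\rho_2:=\rho_1/(100M)$. For $z\in\Gamma\cap B_1$, let $\rho(z)$ be the largest $\rho\le\rho_2$ with $\rho\int_{\Gamma\cap B_\rho(z)}k^2\le\gamma_0$. By smoothness, $\rho(z)$ has a positive lower bound. Call $z\in\Gamma\cap B_{1/2}$ \emph{good} if $\rho(z)<\rho_2$ and $\rho(\cdot)\ge\rho(z)/2$ on $\Gamma\cap B_{M\rho(z)}(z)$. We claim that, for a suitable $M=M(\Theta_*)$,
\begin{equation}\label{good}
\rho(z)\int_{\Gamma\cap B_{M\rho(z)}(z)}f^2\ge\frac1M\qquad\text{at every good point.}
\end{equation}
Otherwise, take counterexamples with $M\to\infty$ and rescale them by $\rho(z)$. Their curvatures are locally bounded in $L^2$, and $f\to0$ locally in $L^2$. Since $\int_{\Gamma\cap B_2}k^2\ge\gamma_0/2$, the norm of $W$ in $L^2(\Gamma\cap B_2)$ does not tend to zero. By Lemma \ref{sv}, neither does $\|U\|_{0,3}$. Lemma \ref{limit} gives $\Theta_*\ge2$, a contradiction.

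Constants may now depend on $M$. Going through the dyadic classes of radii in increasing order, select a maximal disjoint family of balls $B_{M\rho_i}(z_i)$ with $z_i$ good and $\rho_i=\rho(z_i)$. By \eqref{good}, $\sum_i\rho_i^{-1}\le M\int_{\Gamma\cap B_1}f^2$.

Let $z\in\Gamma\cap B_{1/4}$ with $\rho(z)<\rho_2$. If $z$ is not good, move by at most $M\rho(z)$ to a point where $\rho$ is less than half as large, and repeat. We arrive at a good point $z'$ with $|z-z'|\le2M\rho(z)$ and $\rho(z')\le\rho(z)$. Hence the points with $s\le\rho(z)<2s\le\rho_2$ lie within distance $Cs$ of the points $z_i$ with $\rho_i\le4s$. They can be covered by $C\#\{i:\rho_i\le4s\}$ balls of radius $s$, each contributing at most $\gamma_0/s$ to $\int k^2$. The sum over dyadic $s$ is at most $C\sum_i\rho_i^{-1}$. The points with $\rho(z)=\rho_2$ contribute at most $C\rho_2^{-3}$.
\end{proof}

For even profiles, a point of vapor off the axis forces $\Theta$ below the threshold.

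\begin{proposition}\label{offaxis}
For every $N\ge1$ there are $M\ge4$ and $C_N$ with the following property. Let $\Gamma$ be even, $z\in\Gamma$, and $h>0$. Suppose that $\Theta(z',Mh)\le2+1/M$ for all $z'\in\Gamma\cap B_h(z)$, and that some $p\in A\cap B_{Nh}(z)$ satisfies $h\le|y(p)|\le Nh$. Then
\begin{align}
h\int_{\Gamma\cap B_{h/4}(z)}k^2&\le C_N\Big(1+h\int_{\Gamma\cap B_h(z)}f^2\Big),\label{kbound}\\
h^2\int_{\Gamma\cap B_{h/8}(z)}W^2&\le C_N\Big(h^2\int_{\Gamma\cap B_h(z)}f^2+\int_{B_h(z)}|D^2U|^2\Big).\label{Wbound}
\end{align}
\end{proposition}

\begin{proof}
Let $h=1$. We claim that $\Theta(z',1/M)\le2-1/M$ for all such $z'$, if $M$ is large. Otherwise Lemma \ref{mono}(iv) applies, with $m=2$, to a sequence of counterexamples. The axis stays at bounded distance and the limit is even. Its half-line is then even, so it lies on the axis. But it contains a limit of the points $p$, which is absurd.

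Now \eqref{kbound} follows from Lemma \ref{subcrit}. If $\int_{\Gamma\cap B_1(z)}f^2\ge1$, then \eqref{Wbound} follows from $W=k+f$. Otherwise Lemma \ref{sv} applies on balls of a fixed small radius. It bounds the left-hand side of \eqref{Wbound} by $C_N(\int_{B_1(z)}|D^2U|^2)^2$, and this integral is at most $C$ by Lemma \ref{mono}(iii).
\end{proof}

\section{Estimates near the tip of a groove}\label{sec5}

We first compare the elastic energy released by a notch with its length. Let $\mathcal Z$ be the space of those $Z\in H^2_{\rm loc}(\R^2)$ with $D^2Z\in L^2$ and $Z=\nabla Z=0$ on $S$. The Poincar\'e inequality on circles gives
\begin{equation}\label{hardy}
\int\big(|z|^{-4}Z^2+|z|^{-2}|\nabla Z|^2\big)\le C\int|D^2Z|^2 ,
\end{equation}
so the compactly supported elements are dense in $\mathcal Z$. For a closed set $B\supset S$ define
\[
\G(B):=\inf\Big\{\frac12\int(\Delta Z)^2:\ Z\in\mathcal Z,\ Z=\UI\text{ on }B\Big\}.
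\]
This quantity is nondecreasing in $B$ and homogeneous of degree one under dilations. For $\Lambda>0$ consider the truncated parabolic region
\[
P_\Lambda:=\{z:\ |z|+x\le\Lambda,\ x\le0\}.
\]

\begin{lemma}\label{parabola}
There is $\vartheta<1$ such that $\G(P_\Lambda)=\vartheta\Lambda$.
\end{lemma}

\begin{proof}
Write $\sqrt z=\alpha+i\beta$ with $\alpha\ge0$, and let $2\alpha_0^2=\Lambda$. The whole parabolic region $\{|z|+x\le\Lambda\}$ is $\{\alpha\le\alpha_0\}$. Let $Z:=\UI$ there, and $Z:=\frac4{3\sqrt{2\pi}}(3\alpha_0^2\alpha-2\alpha_0^3)$ elsewhere. Then $Z\in\mathcal Z$, and $Z$ is harmonic where $\alpha>\alpha_0$. Since $\Delta\UI=\sqrt{2/\pi}\,\alpha/|z|$,
\[
\frac12\int(\Delta Z)^2=\frac4\pi\int_0^{\alpha_0}\!\int_\R\frac{\alpha^2}{\alpha^2+\beta^2}\de\beta\de\alpha=\Lambda .
\]
The function $Z$ is admissible for $P_\Lambda$. It is not a minimizer, because $\Delta Z$ jumps across the part of the parabola in $\{x>0\}$.
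\end{proof}

\begin{lemma}\label{nofinger}
Let $B\subset\{x\le0\}$ be an even closed convex set with nonempty interior and smooth boundary. Suppose that $0\in B$ and that the recession cone of $B$ is $S$. There is no $U\in H^2_{\rm loc}(\R^2)$ that vanishes on $B$, is biharmonic outside $B$, and satisfies
\[
D^2(U-\sqrt2\,\UI)\in L^2(\R^2),\qquad k=\tfrac12(\Delta U)^2\ \text{ on }\partial B .
\]
\end{lemma}

\begin{proof}
Suppose that $U$ exists. Then $Z:=\UI-U/\sqrt2$ is admissible for $\G(B)$ and biharmonic outside $B$. By \eqref{hardy} it is the minimizer. Let $\chi\in C_c^\infty(\R^2\setminus S;[0,1])$, and let $B_s$ be the image of $B$ under the flow of $\chi(z)z$. As $B$ is star-shaped about $0$, we have $B_s\subset e^sB$ and $\G(B_s)\le e^s\G(B)$ for $s\ge0$. Hadamard's formula gives
\[
\frac14\int_{\partial B}(\Delta U)^2\chi\,z\cdot n=\frac{\mathrm d}{\mathrm ds}\G(B_s)\Big|_{s=0}\le\G(B).
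\]
Since $z\cdot n\ge0$, we may let $\chi$ increase to $1$, and we get $\Lambda:=\frac12\int_{\partial B}k\,z\cdot n\le\G(B)$.

On the other hand, $\Lambda$ is the integral of the support function of $B$ over the normal angles in $(0,\pi/2)$. For every $z=(x,y)\in B$ this gives
\[
\Lambda\ge\int_0^{\pi/2}(x\cos\omega+|y|\sin\omega)^+\de\omega=|z|+x .
\]
Hence $\Lambda>0$ and $B\subset P_\Lambda$. By Lemma \ref{parabola} we obtain $\Lambda\le\vartheta\Lambda$, a contradiction.
\end{proof}

Now let $\Gamma$ be an even profile and let $\xi:=\max_Ax$. In the rest of this section the origin is placed at $(\xi,0)$, which need not belong to $A$. Set
\[
\Gamma(\rho):=\Gamma\cap\{x>-\rho\},\quad w(\rho):=\max\{|y|:(x,y)\in A,\ x\ge-\rho\},\quad\theta(\rho):=\min\Big\{1,\frac{w(\rho)}\rho\Big\}.
\]
At a deepest point the tangent to $\Gamma$ is parallel to $\mathbf e_2$, so that
\begin{equation}\label{blunt}
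\theta(\rho)=1\quad\text{for all sufficiently small }\rho .
\end{equation}
We assume that, for some $R>0$ and some small $\delta>0$,
\begin{equation}\label{top}
\|U-\sqrt{2+\delta}\,\UI\|_{0,R}\le\delta^2 .
\end{equation}
A scale $r\le\delta R$ is called \emph{flat} if
\begin{equation}\label{flat}
\int_{r/4}^R\theta(\rho)^3\frac{\mathrm d\rho}\rho\le C_1\delta^{5/2},
\end{equation}
where $C_1$ is a universal constant fixed in Section \ref{sec6}. Since $w$ is nondecreasing, \eqref{flat} implies $\theta\le C\delta^{5/6}$ on $[r/4,R/2]$. We measure the size of the tip, the tilt of the flanks, and the influence of larger scales by
\[
H(r):=\sup_{\rho\le r}\rho\,\theta(\rho)^{5/2},\quad\tf(r):=\int_{\Gamma(4r)}n_1^2,\quad
\beta(r):=\delta^4\Big(\frac rR\Big)^\alpha+\int_r^R\Big(\frac r\rho\Big)^\alpha\theta(\rho)^3\frac{\mathrm d\rho}\rho .
\]
The universal exponent $\alpha\in(0,1)$ is chosen below. At a flat scale, $H=H(r)$ satisfies $H\le w(r)\le C\delta^{5/6}r$ and
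\begin{equation}\label{envelope}
w(\rho)\le H^{2/5}\max\{H,\rho\}^{3/5}\quad(\rho\le r),\qquad\int_0^r\theta^3\le6H .
\end{equation}

\begin{proposition}\label{slice}
For every $\eps>0$ there are $\delta_\eps,C_\eps>0$ with the following property. Assume \eqref{top} with $\delta\le\delta_\eps$. Let $r$ be flat, let $\D\ge\int_\Gamma f^2$, and evaluate $H,\tf,\beta$ at $r$. Then
\begin{gather}
\delta\le C\sqrt{\D\tf}+C\sqrt{(\tf+H)/r},\label{force}\\
\int_{\Gamma(r)}y^2W^2+\Big|\int_\Gamma\psi\,y\,n_2W\Big|\le C\Big(\int_{\Gamma(4r)}y^2f^2+H+r\beta\Big),\label{work}\\
H\le\eps\,\tf+C_\eps(H^2\D+r\beta).\label{core}
\end{gather}
Here $\psi=\psi(x)$ is any smooth function vanishing for $x\le-r$, with $|\psi^{(j)}|\le Cr^{-j}$ for $j\le2$.
\end{proposition}

\begin{proof}
By \eqref{top}, Lemma \ref{mono}(i), and the $C^{1,1/2}$ regularity of $\UI$,
\begin{equation}\label{Thetatop}
\Theta(z,R/2)\le2+C\sqrt\delta\qquad\text{for }|z|\le4r .
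\end{equation}
Lemma \ref{mono}(iii), centered at a deepest point of $A$, then gives $\|U\|_{0,\rho}\le C$ for $r/4\le\rho\le R$. We divide the proof into five steps.

\medskip\noindent\textbf{Step 1.} Let $\ef(\rho):=\min_K\|U-K\UI\|_{0,\rho}^2$ and $\gf(\rho):=\int_0^\rho\theta^3$. We prove that
\begin{equation}\label{excess}
\ef(\rho)\le C\big(\beta(\rho)+\gf(\rho)/\rho\big)\qquad\text{for }r/4\le\rho\le R .
\end{equation}

We begin by cutting off $\UI$ near $A$. Let $\rho_*:=\sup\{\rho\le r/4:w(\rho)\ge\rho/100\}$, which is positive by \eqref{blunt}. Put $\rho_j:=2^j\rho_*$ and $w_j:=w(\rho_{j+1})$. Take a dyadic partition of unity $(\psi_j)_{j\ge0}$ on $\{x\le\rho_*\}$, with $\psi_0$ supported in $\{|x|\le\rho_1\}$ and $\psi_j$ in $\{\rho_{j-1}\le-x\le\rho_{j+1}\}$. Take $\chi\in C_c^\infty((-3,3);[0,1])$ equal to $1$ on $[-2,2]$, and define
\[
\zeta:=\sum_j\psi_j(x)\chi(y/w_j).
\]
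Then $\zeta=1$ near $A\cup S$. Let $r/4\le\rho\le R/16$. By \eqref{cubic}, the $j$-th rectangle contributes at most $Cw_j^3/\rho_j^2$ to the left-hand side of
\begin{equation}\label{cut}
\rho\|\zeta\UI\|_{0,\rho}^2+\int_{B_\rho\cap\operatorname{supp}\zeta}|D^2\UI|^2\le C\gf(8\rho).
\end{equation}
If $\phi\in H_0^2(B_\rho\setminus A)$, then $\|D^2(\zeta\phi)\|_{L^2}\le C\|D^2\phi\|_{L^2}$. This follows from the Poincar\'e inequality in each rectangle, since every line $\{x=\text{const}\le0\}$ meets $A$ there. Moreover $\int\Delta\UI\Delta\phi=\int\Delta\UI\Delta(\zeta\phi)$. Consequently $Z_K:=U-K(1-\zeta)\UI$ vanishes on $A$, and
\begin{equation}\label{almost}
\Big|\int\Delta Z_K\Delta\phi\Big|\le C|K|\,\gf(8\rho)^{1/2}\|D^2\phi\|_{L^2}.
\end{equation}

We claim that, for a universal $\kappa\in(0,1/4)$,
\begin{equation}\label{decay}
\ef(\kappa\rho)\le\tfrac12\ef(\rho)+C\gf(8\rho)/\rho .
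\end{equation}
Fix $\kappa$, and suppose that \eqref{decay} fails along a sequence with $\rho=1$ and $C\to\infty$. Then $\gf(8)/\ef(1)\to0$. In particular $\gf(8)\to0$ and $w(1)\to0$. Let $K$ be optimal for $\ef(1)$; these numbers are bounded. By \eqref{cut} and \eqref{almost}, a subsequence of $Z_K/\sqrt{\ef(1)}$ converges weakly in $H^2(B_1)$ to an even function $Z$ with $\|Z\|_{0,1}\le1$, biharmonic outside $S$. By the Poincar\'e inequality in $y$, both $Z$ and $\nabla Z$ vanish on $S$.

Lemma \ref{tip}(i) provides $b$ such that $Z':=Z-b\UI$ satisfies $|Z'|+|z||\nabla Z'|\le C|z|^{7/4}$. Put $K':=K+b\sqrt{\ef(1)}$. Test \eqref{almost} for $Z_{K'}$ with $Z_{K'}$ times the fourth power of a cut-off in $B_{2\kappa}$. The resulting Caccioppoli inequality and the strong convergence in $H^1$ give $\limsup\ef(\kappa)/\ef(1)\le C\kappa^{1/2}$. This is a contradiction for small $\kappa$.

We iterate \eqref{decay}, starting from \eqref{top}, and define $\alpha$ by $\kappa^\alpha=1/2$. This gives
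\[
\ef(\rho)\le C\delta^4\Big(\frac\rho R\Big)^\alpha+C\int_\rho^R\Big(\frac\rho s\Big)^\alpha\frac{\gf(s)}{s^2}\de s ,
\]
and \eqref{excess} follows by Fubini's theorem.

\medskip\noindent\textbf{Step 2.} We show that there is $K$ with
\begin{equation}\label{Kest}
\|U-K\UI\|_{0,8r}^2\le C(\beta+H/r),\qquad|K^2-2-\delta|\le C\omega,\qquad\omega:=\delta^{5/4}+\sqrt{H/r}.
\end{equation}
The first bound follows from \eqref{excess} and \eqref{envelope}, and its right-hand side is at most $C\omega^2$.

For the second bound, let $r\le\rho\le R/2$. On $B_\rho\setminus B_{\rho/2}$ write $v=K_\rho v_{\rm I}+\tilde v$, where $v_{\rm I}$ is the angular part of $\UI$ and $K_\rho$ is optimal for $\ef(\rho)$. As a periodic function, $v_{\rm I}$ is of class $C^2$. It solves the Euler equation of $\qf$, except for a jump of its third derivative at $\pi$. Therefore $\qf(v)\le\qf(\tilde v)+C|v(s,\pi)|$. The function $v(s,\cdot)$ has a double zero in the arc $\mathcal I:=\{|\varphi-\pi|\le C\theta(\rho)\}$. Using \eqref{cubic} we find
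\[
|v(s,\pi)|\le C\theta(\rho)^{3/2}\|v_{\varphi\varphi}\|_{L^2(\mathcal I)}\le C\theta(\rho)^3+C\|\tilde v_{\varphi\varphi}\|_{L^2}^2 .
\]
Hence $\int_{\rho/2}^\rho\df\de r'/r'\le C(\ef(\rho)+\theta(\rho)^3)$. We sum over dyadic radii and use Lemma \ref{mono}(ii), \eqref{excess}, and \eqref{flat}:
\[
0\le\Theta(0,R/2)-\Theta(0,r)\le C(\delta^{5/2}+H/r).
\]
Since $\Theta(0,R/2)=2+\delta+O(\delta^2)$ and $\Theta(0,r)=K^2+O(\omega)$, we obtain \eqref{Kest}.

\medskip\noindent\textbf{Step 3.} We prove \eqref{force}. We may assume that $\D\tf$ and $(\tf+H)/r$ are smaller than a universal constant. Let $\chi_1\in C_c^\infty((-2,2);[0,1])$ be equal to $1$ on $[-1,1]$ and nondecreasing on $(-2,0)$. Take $X=\chi_1(x/s)\chi(y/r)\mathbf e_1$ in \eqref{rellich}, with $s\in\{r/2,r\}$. By \eqref{Kest} and Lemma \ref{tip}(ii),
\begin{equation}\label{Jint}
\int_\Gamma W\,n_1\,\chi_1(x/s)=2+\delta+O(\omega).
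\end{equation}
Let $\mathsf n(x)$ be the number of points of $\Gamma$ at depth $x$. For almost every $x\in(-2r,0)$ it is even and at least $2$. We have $\int_\Gamma k\,X\cdot n=\int_\Gamma\dv_\Gamma X$ and $|n_2|\le n_2^2+n_1^2$. The coarea formula and \eqref{Jint} with $s=r$ thus give
\[
\frac1r\int_{-2r}^{-r}\chi_1'(x/r)\,\mathsf n(x)\de x\le2+\delta+C\omega+\sqrt{\D\tf}+C\tf/r<4 .
\]
So there is $\rho\in(r,2r)$ for which $\Gamma(\rho)$ is a single arc, transversal to $\{x=-\rho\}$. Orient it with the vapor on its left, and let $\phi$ be its tangent angle. Then $k=\phi'$ and $n_1=\sin\phi$. By the theorem of turning tangents, $\phi$ starts in $(-\pi/2,\pi/2)$ and ends in $(\pi/2,3\pi/2)$. Hence $\int_{\Gamma(\rho)}kn_1^+\le2$. Since $W\ge0$, formula \eqref{Jint} with $s=r/2$ yields
\[
2+\delta-C\omega\le\int_{\Gamma(\rho)}Wn_1^+\le2+\sqrt{\D\tf}.
\]
For small $\delta$ the term $C\delta^{5/4}$ can be absorbed, and \eqref{force} follows.

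\medskip\noindent\textbf{Step 4.} We prove \eqref{work}. For $z\in\Gamma(r)$ off the axis, let $h(z):=|y(z)|/4$, and let $\mathcal N\subset B_{4r}$ be the union of the balls $B_{h(z)}(z)$. By \eqref{envelope}, \eqref{cubic}, and \eqref{Kest},
\[
\int_{\mathcal N}|D^2U|^2\le C(r\beta+H)+C\int_H^\infty\frac{(H^{2/5}\rho^{3/5})^3}{\rho^3}\de\rho\le C(r\beta+H).
\]
Choose centers $z_i$ such that the balls $B_{h_i/16}(z_i)$ cover the part of $\Gamma(r)$ off the axis and the balls $B_{h_i}(z_i)$ have bounded overlap. By \eqref{Thetatop}, Proposition \ref{offaxis} applies with $N=4$ and $p=z_i$. Summing \eqref{Wbound} bounds the first term of \eqref{work}.

For the second term, take a partition of unity $(\chi_i)$ on this part of $\Gamma(r)$, with $\chi_i$ supported in $B_{h_i}(z_i)$ and $|D^j\chi_i|\le Ch_i^{-j}$. The fields $X_i:=\chi_i\psi\,y\,\mathbf e_2$ satisfy $|DX_i|+h_i|D^2X_i|\le C$. Every circle about $z_i$ meets $A$, so the Poincar\'e inequality gives $|\J(U,X_i)|\le C\int_{B_{h_i}(z_i)}|D^2U|^2$. We conclude by summing \eqref{rellich} over $i$.

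\medskip\noindent\textbf{Step 5.} We prove \eqref{core} by contradiction. If it fails for some $\eps$, we find a sequence with $\delta\to0$ which, after rescaling, satisfies
\[
H=1,\qquad\tf\le1/\eps,\qquad\D\to0,\qquad r\beta\to0,\qquad r\to\infty .
\]
Choose $\rho\le r$ with $\rho\,\theta(\rho)^{5/2}\ge1/2$. Then $\rho\ge1/2$, and there is $p\in\Gamma$ with $x(p)\ge-\rho$ and $|y(p)|=w(\rho)\ge c\rho^{3/5}$.

Suppose first that $\rho\to\infty$. Starting from $p$, follow $\Gamma$ in the direction of increasing $x$ up to the first point $z$ where $|n_2|\le1/2$; possibly $z=p$. Since $x\le0$ on $\Gamma$, this arc has length at most $2\rho$. Hence
\[
h:=|y(z)|\ge c\rho^{3/5}-\sqrt{2\rho\tf}\to\infty .
\]
By \eqref{kbound}, $\int_{\Gamma\cap B_{h/4}(z)}k^2\to0$. Thus $n_1^2\ge1/2$ on arcs through $z$ of diverging length. This contradicts $\tf\le1/\eps$.

Suppose now that $\rho$ stays bounded. By \eqref{envelope} the points $p$ are bounded, and they stay away from the axis. Proposition \ref{offaxis} then bounds $k$ in $L^2$ on every bounded set, including near the axis. By \eqref{Kest}, we have $K^2\to2$ and $\int_{B_r}|D^2(U-K\UI)|^2\le C$. In view of \eqref{Thetatop}, Lemma \ref{limit} applies with center $p$. The limit set $B$ is even and convex, and $\max_Bx=0$. It therefore contains $0$ and has recession cone $S$. Up to the sign of $U$, the limit contradicts Lemma \ref{nofinger}.
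\end{proof}

\section{Formation of the singularity}\label{sec6}

Fix a cracked configuration with $K(0)^2=2+\delta$, where $\delta>0$ is small. We return to the coordinates of Section \ref{sec3}, but the quantities $\Gamma(\rho),w,\theta,H,\tf,\beta$ remain centered at $(\xi,0)$. Constants $C_*$ may depend on the configuration, on $\delta$, and on $c_0$. The first lemma limits the energy available to nearby profiles.

\begin{lemma}\label{lower}
There is $\eta_1>0$ with the following property. Let $\Gamma$ be an even profile with $d_H(\Gamma,\Gamma_*)\le\eta_1$ and $\F(\Gamma)\le\F_*+\eta_1$, and let $\mathsf m:=|A\triangle A_*|$. Then there is $\Lambda>0$ such that
\begin{gather}
\F(\Gamma)-\F_*\ge-\delta\xi-\tfrac\delta2|\xi|+c\Lambda-C_*\mathsf m^{3/4},\label{low1}\\
d_H(\Gamma,\Gamma_*)\le C_*(|\xi|+\Lambda+\sqrt{\mathsf m}),\label{low2}\\
w(\rho)^2\le\Lambda^2+2\Lambda\rho,\quad\int_{\Gamma(\rho)}n_1^2\le8\Lambda,\quad\Ha(\Gamma(\rho))\le2\rho+4\Lambda\qquad(\rho\le a/4).\label{low3}
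\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We estimate the length. The reflection has exactly two fixed points on $\Gamma$. Hence $\gamma:=\Gamma\cap\{0\le y\le\ell/2\}$ is an arc from $\{y=\ell/2\}$ to a point $(\xi_a,0)$. Let $\tau$ be its unit tangent. Prolong $\gamma_*$ along the axis. In a tubular neighborhood, let $d$ be the signed distance from this curve, positive on the side of the film. Let $\tau_*$ be its unit tangent, extended constantly along normals. Near the axis we have $\tau_*=\mathbf e_1$ for $x>-a$. Define
\[
\Lambda:=\xi_a-\xi+\int_\gamma(1-\tau\cdot\tau_*).
\]
Stokes' theorem gives $\int_\gamma\tau\cdot\tau_*=\Ha(\gamma_*)+\xi_a+O(C_*\mathsf m)$, so that
\begin{equation}\label{length}
\Ha(\Gamma)\ge2\Ha(\gamma_*)+2\xi+2\Lambda-C_*\mathsf m .
\end{equation}
By Lemma \ref{cont} and the bound on $\F(\Gamma)$, the integral $\int_\gamma(1-\tau\cdot\tau_*)$ exceeds $\xi-\xi_a$ by at most $o(1)$ as $\eta_1\to0$. Let $p$ be a deepest point of $\gamma$. The part of $\gamma$ after $p$ runs back to $(\xi_a,0)$, and it contributes at least $2(\xi-\xi_a)-o(1)$ to this integral. So the integral is itself $o(1)$.

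It follows that, after passing through a point $z$ with $x\ge-a/2$, the arc $\gamma$ stays in $\{x>-a\}$. If $l(z)$ denotes the length of $\gamma$ from $z$ to its end, then
\[
\Lambda\ge l(z)+x-\xi .
\]
For $z=p$ this gives $\Lambda\ge\xi-\xi_a$, and hence $\int_\gamma(1-\tau\cdot\tau_*)\le2\Lambda$. If $p$ follows $z$, then $l(z)\ge|z-p|+|y(p)|\ge|z-\xi\mathbf e_1|$. If $p$ precedes $z$, then $\Lambda\ge l(p)\ge\xi-x+|y|\ge|z-\xi\mathbf e_1|$. In both cases $z-\xi\mathbf e_1\in P_\Lambda$. Thus
\begin{equation}\label{inP}
A\cap\{x\ge-a/2\}\subset\xi\mathbf e_1+P_\Lambda .
\end{equation}
In particular $\Lambda>0$. Together with $n_1^2\le2(1-\tau\cdot\mathbf e_1)$, these facts give \eqref{low3}.

Stokes' theorem for the field $|d|\tau_*$ yields $\int_\gamma|d|\le C_*\mathsf m+2\Lambda\max_\gamma|d|$. Also $\max_\gamma d^2\le C\int_\gamma|d|$, because $d$ is $1$-Lipschitz. Therefore
\begin{equation}\label{dist}
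\max_\gamma d^2+\int_\gamma|d|\le C_*(\mathsf m+\Lambda^2),
\end{equation}
which implies \eqref{low2}.

\medskip\noindent\textbf{Step 2.} We estimate the elastic energy. In this step $\UI$ and the elements of $\mathcal Z$ are centered at $\xi\mathbf e_1$. By Lemma \ref{tip}, $U^\xi=K(\xi)\chi\UI+\widetilde U$. Here $\chi$ is a fixed cut-off, equal to $1$ near the origin and with small support, and $\|\widetilde U\|_{W^{2,8}}\le C_*$.

Let $Z_\Lambda$ be the minimizer for $\G(P_\Lambda)$. By scaling and \eqref{hardy}, $\frac12\int(\Delta(\chi Z_\Lambda))^2\le(\vartheta+o(1))\Lambda$ as $\Lambda\to0$.

Next take a Whitney partition of unity on the complement of $A^\xi$, and let $\zeta$ be the sum of those elements whose support meets $A$. Consider a point of $A\setminus A^\xi$ with $y>0$. Moving from it along the normal to $\gamma_*$, we meet a point $z\in\gamma$ within distance $d(z)$. Hence, up to reflection, $\{\zeta\ne0\}$ is covered by the balls $B_{Cd(z)}(z)$ with $z\in\gamma$. By Vitali's lemma its area is at most $C\int_\gamma|d|$. The Hardy inequality in $L^8$, H\"older's inequality, and \eqref{dist} give
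\[
\int|D^2(\zeta\widetilde U)|^2\le C_*(\mathsf m+\Lambda^2)^{3/4}.
\]

By \eqref{inP}, the function $U':=U^\xi-K(\xi)\chi Z_\Lambda-\zeta\widetilde U$ belongs to $H_A\cap H_{A^\xi}$. We apply \eqref{dual} to $A^\xi$ and use Young's inequality. For small $\delta$ and $\eta_1$,
\[
\E(A)\ge I(U')\ge\E(A^\xi)-(1+\vartheta)\Lambda-C_*\mathsf m^{3/4}.
\]
By \eqref{irwin}, $\E(A^\xi)\ge\E(A_*)-(2+\delta)\xi-\frac\delta2|\xi|$. Adding \eqref{length} gives \eqref{low1} with $c=1-\vartheta$.
\end{proof}

We also need a continuation criterion for the planar model.

\begin{proposition}\label{criterion}
Let $c_0=0$. If a maximal regular solution has finite lifespan $T$ and stays at positive distance from the substrate, then \eqref{blowup} holds.
\end{proposition}

\begin{proof}
The energy is bounded, so by Lemma \ref{sv} a bound on $k$ implies a bound on $W$. It suffices to assume that $W$ is bounded on $[0,T)$ and to reach a contradiction. Constants in this proof may depend on the solution. By \eqref{diss}, the function $\mathsf k(t):=1+\int_{\Gamma_t}k^2$ is integrable on $(0,T)$.

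The function $\Delta U$ is harmonic in $\Omega$, and it is bounded on $\Gamma$ and near the substrate. It is therefore bounded, and $D^2U$ is bounded in BMO near $\Gamma$. Let $Q$ be the mean of $D^2U$ on a small ball $B_\rho(z)$ with $z\in\Gamma$. Since $\nabla U$ vanishes at $z$ and at a point of $\partial B_\rho(z)$, we have $|Q\mathbf e|\le C$ for some unit vector $\mathbf e$. Also $|\operatorname{tr}Q|\le C$, and so $|Q|\le C$. Thus $\int_{B_\rho(z)}|D^2U|^2\le C\rho^2$. Lemma \ref{sv} with $\rho=c/\mathsf k(t)$ gives
\begin{equation}\label{neck}
W\le C\,\mathsf k(t)\,d
\end{equation}
at the ends of every nearly normal chord of length $d$ in the film.

We now follow Huisken's distance comparison \cite{Hu2}. On the lift of $\Gamma_t$ to $\R^2$, let $d$ and $l$ be the extrinsic and the intrinsic distance of two points, and let $\varrho(t):=\inf d/l$. If $\varrho$ is below a fixed small constant, the infimum is attained at two distinct points. Choose a minimizing chord of least length. It is nearly normal at both ends, and its interior does not meet the curve.

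By the second variation inequality in \cite{Hu2}, the curvature terms give a nonnegative contribution to $\partial_td$. The terms $Wn$ lengthen a chord in the vapor. By \eqref{neck}, they shorten a chord in the film at a rate at most $C\mathsf kd$. Moreover $\partial_tl=\int k(W-k)\le Cl$. Hence $\varrho'\ge-C\mathsf k\varrho$ for almost every time at which $\varrho$ is small. We conclude that $\varrho\ge c$ on $[0,T)$.

Suppose that the curvature is unbounded, and rescale parabolically at points where $|k|$ reaches its maximum over all earlier times. The rescaled curves have uniform curvature and chord-arc bounds. By Lemma \ref{schauder}, the rescaled $W$ tends to zero in $C^{0,1/2}$. By parabolic Schauder estimates, a subsequence converges in $C^2_{\rm loc}$ to a non-flat ancient curve shortening flow of complete noncompact curves with $d/l\ge c$. By Huisken's monotonicity formula \cite{Hu1}, its blow-down is a self-shrinking curve with the same chord-arc bound. This is a line of multiplicity one, and the same formula then forces the ancient flow to be flat, a contradiction.

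So the curvature is bounded and $\varrho\ge c$. By Lemma \ref{lwp} the solution extends beyond $T$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first fix a small universal $\eps$, determined in Step 3, and then a small $\delta_0\le\delta_\eps$. Given the configuration, Lemma \ref{tip} provides $R\le a/4$ with $\|U^0-K(0)\UI\|_{0,R}\le\delta^2/2$. We then choose a small length $L$, and finally $\eta$, small in terms of $L$.

\medskip\noindent\textbf{Step 1.} We derive a priori bounds on any interval $[0,T_1]\subset[0,T)$ on which $t\le L^2$ and $\xi(t)\le L$. Set
\[
\D(t):=\int_{\Gamma_t}(f^2+V^2),\qquad\mathsf D(t):=\int_0^t\!\int_{\Gamma_{t'}}V^2\de t' .
\]
By Lemma \ref{cont}, $\F(\Gamma_0)\le\F_*+o(1)$ and $\mathsf m(0)\to0$ as $\eta\to0$. The lengths are bounded, so $\mathsf m(t)\le\mathsf m(0)+C_*L\,\mathsf D(t)^{1/2}$. As long as $d_H(\Gamma_t,\Gamma_*)\le\eta_1$, we obtain from \eqref{diss}, \eqref{low1}, and Young's inequality that
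\[
\tfrac12\mathsf D(t)+c\Lambda(t)\le\delta\xi(t)+\tfrac\delta2|\xi(t)|+C_*L^{6/5}.
\]
Since $f=V-c_0$, for small $L$ this implies
\begin{equation}\label{apriori}
\xi(t)>-L,\qquad\Lambda(t)+\int_0^t\D\le C\delta L,\qquad d_H(\Gamma_t,\Gamma_*)\le C_*L^{3/4},
\end{equation}
where the last bound comes from \eqref{low2}. By continuity, \eqref{apriori} holds on all of $[0,T_1]$. By Lemma \ref{cont}, so does \eqref{top}, centered at $(\xi(t),0)$.

We shall show that neither $T_1=L^2$ nor $\xi(T_1)=L$ is possible. It follows that $T\le L^2$ and that \eqref{apriori} holds on $[0,T)$. Together with Proposition \ref{criterion}, this proves the theorem. Assume from now on that one of the two equalities holds.

\medskip\noindent\textbf{Step 2.} We select a depth $x_0\in(L/2,L)$ near which little energy is dissipated. For $m\ge0$ set
\[
s_m:=16^{-m}\delta^{-3}L,\qquad r_m:=s_m/8 .
\]
For small $L$ we have $s_0\le\delta R$ and $c_0s_0\le\delta^3$. If $r_m$ is flat at time $t$, let
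\[
E_m(t):=\int_{\Gamma_t(4r_m)}y^2(f^2+V^2)+H(r_m)^2\D(t),
\]
and otherwise let $E_m(t):=0$. We claim that
\begin{equation}\label{packing}
\sum_mE_m(t)/s_m^2\le C\delta^{5/3}\D(t).
\end{equation}
By \eqref{blunt}, only finitely many $r_m$ are flat at a given time. For a point $z\in\Gamma_t$, consider the smallest flat $r_m$ with $z\in\Gamma_t(4r_m)$. Then $|y|\le C\delta^{5/6}r_m$, and the sum of $y^2/s_j^2$ over $j\le m$ is geometric. This takes care of the first term of $E_m$. For the second term, let $\underline r$ be the smallest flat $r_m$. By the monotonicity of $w$,
\[
H(r_m)^2\le w(\underline r)^2+C\int_{\underline r}^{2r_m}\rho\,\theta(\rho)^5\de\rho .
\]
Dividing by $s_m^2$, summing, and using \eqref{flat}, we obtain \eqref{packing}.

For $x_0\in\R$ let
\[
b_m:=s_m^{-3}\int_{\{t\le T_1:\,|\xi(t)-x_0|\le s_m\}}E_m(t)\de t .
\]
By Fubini's theorem, \eqref{packing}, and \eqref{apriori}, we have $\int_\R\sum_mb_m\de x_0\le C\delta^{8/3}L$. The image of the measure $\D\de t$ under $\xi$ has mass at most $C\delta L$. By Chebyshev's inequality and the weak-type estimate for the maximal function, we can fix $x_0\in(L/2,L)$ such that
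\begin{equation}\label{x0}
\sum_mb_m\le C\delta^{8/3},\qquad\int_{\{t\le T_1:\,|\xi(t)-x_0|\le s\}}\D\de t\le C\delta s\quad\text{for all }s>0 .
\end{equation}

\medskip\noindent\textbf{Step 3.} Let $t_0$ be the first time in $[0,T_1]$ at which $\xi=x_0$, or $t_0:=T_1$ if there is none. With $\Gamma_t^m:=\Gamma_t\cap\{x>x_0-s_m\}$, define
\begin{gather*}
q_m:=s_m^{-3}\sup_{t\le t_0}\int_{\Gamma_t^m}y^2,\qquad p_m:=s_m^{-3}\int_0^{t_0}\!\int_{\Gamma_t^m}n_1^2\de t,\\
J_m:=\{t\le t_0:\xi(t)>x_0-r_m\},\qquad\tau_m:=|J_m|/s_m^2 .
\end{gather*}
We prove by induction that
\begin{equation}\label{induction}
\sum_{j=0}^m(q_j+p_j)\le\delta^{5/2}\qquad\text{for every }m .
\end{equation}
By \eqref{low3} and \eqref{apriori}, $q_0+p_0\le C\delta^4$. Assume \eqref{induction} for some $m$.

\emph{Flatness.} Let $j\le m$, and consider a point of $\Gamma_t$ with $x>x_0-s_j/2$ and $|y|=h$. It lies on an arc of $\Gamma_t^j$ of length $\frac12\min\{h,s_j\}$ on which $|y|\ge h/2$. Hence $h^3\le Cq_js_j^3$. For $t\in J_m$ this gives
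\[
\theta(\rho)^3\le Cq_j\qquad\text{if }s_j/64\le\rho\le s_j/4 .
\]
For $s_0/4\le\rho\le R$, \eqref{low3} gives $\theta(\rho)^3\le C\delta^6(s_0/\rho)^{3/2}$. These bounds determine a universal $C_1$ for which $r_m$ is flat at all times in $J_m$. They also give
\[
\beta(r_m)\le C\beta_m,\qquad\beta_m:=\delta^416^{-\alpha m}+\sum_{j\le m}16^{-\alpha(m-j)}q_j,\qquad\sum_{j\le m}\beta_j\le C\delta^{5/2}.
\]
We may now use Proposition \ref{slice} at the scale $r_m$ for $t\in J_m$. Note that $\Gamma_t(4r_m)\subset\Gamma_t^m$ at these times.

\emph{The groove crosses the scale $s_m$ quickly.} Integrating \eqref{core} in time, we find
\begin{equation}\label{hm}
h_m:=s_m^{-3}\int_{J_m}H(r_m)\de t\le\eps p_m+C_\eps(b_m+\tau_m\beta_m).
\end{equation}
We integrate \eqref{force} over $J_m$ and use the Cauchy--Schwarz inequality and \eqref{x0}. For $\delta$ small in terms of $\eps$,
\[
\delta\tau_m\le C\sqrt{\delta p_m}+C\sqrt{\tau_m(p_m+h_m)}\le C\delta^{7/4}+C\delta^{5/4}\sqrt{\tau_m}+C_\eps\delta^{5/4}\tau_m .
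\]
Therefore
\begin{equation}\label{tau}
\tau_m\le C\delta^{1/2}.
\end{equation}

\emph{The next scale.} Let $\psi=\psi(x)\in[0,1]$ vanish for $x\le x_0-r_m$ and equal $1$ for $x\ge x_0-s_{m+1}$, with $(\psi')^2\le C\psi/s_m^2$ and $|\psi''|\le C/s_m^2$. For $t\le t_0$, it vanishes on $\Gamma_t$ if $t\notin J_m$, and outside $\Gamma_t(r_m)$ otherwise. We have
\[
\frac{\mathrm d}{\mathrm dt}\int_{\Gamma_t}\psi y^2=\int_{\Gamma_t}\psi y^2kV+\int_{\Gamma_t}\psi'y^2n_1V+2\int_{\Gamma_t}\psi\,y\,n_2(W-k+c_0).
\]
In the first integral, $kV\le W^2+f^2+V^2$. By flatness, the second integrand is at most $y^2V^2+C\delta^{5/3}n_1^2$. The curvature term of the third integral is
\[
-2\int_{\Gamma_t}\dv_{\Gamma_t}(\psi\,y\,\mathbf e_2)=-2\int_{\Gamma_t}(\psi n_1^2-\psi'y\,n_1n_2)\le-\int_{\Gamma_t}\psi n_1^2+Cq_ms_m .
\]
Finally, $\int_{\Gamma_t}\psi\,y\,n_2=\int_{A_t}\psi\le Cs_m^2$. We estimate the terms containing $W$ by \eqref{work}, integrate in time, and use \eqref{hm}. This gives
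\begin{equation}\label{recursion}
q_{m+1}+p_{m+1}\le C\iota_m+C(\eps+\delta^{5/3})p_m+C_\eps b_m+C_\eps\tau_m(\beta_m+q_m+c_0s_m),
\end{equation}
where $\iota_m:=s_m^{-3}\int_{\Gamma_0}\psi y^2$. We have $\iota_m=0$ when $r_m\le L/4$, and the finitely many other $\iota_m$ tend to zero with $\eta$. We may thus assume $\sum_m\iota_m\le\delta^4$.

Summing \eqref{recursion} over the indices up to $m$, and using \eqref{x0} and \eqref{tau}, we get
\[
\sum_{j=0}^{m+1}(q_j+p_j)\le C\delta^4+C(\eps+\delta^{5/3})\delta^{5/2}+C_\eps(\delta^{8/3}+\delta^3).
\]
The constant $C$ does not depend on $\eps$. We choose $\eps$ with $C\eps\le1/2$, and then $\delta_0$ so small that the right-hand side is at most $\delta^{5/2}$. This closes the induction.

\medskip\noindent\textbf{Step 4.} Choose $m$ with $2L\le r_m<32L$. Since $\xi>-L$, we have $J_m=[0,t_0]$, and \eqref{tau} gives $t_0\le C\delta^{1/2}L^2<L^2$. By the assumption made at the end of Step 1, it follows that $\xi(t_0)=x_0$. Then $t_0\in J_m$ for every $m$, so all the scales $r_m$ are flat at time $t_0$. This contradicts \eqref{blunt}.
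\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We first find a cracked configuration with $K\ne0$. In a flat film of period and thickness $1$, the Airy function is a nonzero multiple of the squared distance from the surface. It does not vanish on a straight crack of depth $1/2$, so this crack strictly lowers $\E$. Round off the mouth of the crack inside a ball of small radius $\rho$, so as to obtain a cracked configuration. This does not raise $\E$. If the crack is shortened to depth $2\rho$, then by Lemma \ref{cont} the energy is close to that of the flat film. By \eqref{irwin}, $K\ne0$ at some intermediate depth.

Dilating this configuration by a factor $\ell$, at fixed mismatch, multiplies $K^2$ by $\ell$. Theorem \ref{main} therefore applies for all periods in a nonempty open interval. The integer multiples of this interval cover all large $\ell$. Data satisfying \eqref{data} are obtained by tilting the crack faces slightly, rounding the tip, and approximating the resulting smooth even graph in $C^1$ by a trigonometric polynomial. This proves (i).

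For (ii), take $h_0$ independent of the second substrate coordinate. By uniqueness, the solution has the same invariance, and the strain in that direction is identically $e_0^2$. Let $\nu:=\lambda/(2\lambda+2\mu)$, and let $E$ be the $2\times2$ strain in the cross-section. The three-dimensional energy density is
\[
\mu\big(|E|^2+(e_0^2)^2\big)+\tfrac\lambda2(\operatorname{tr}E+e_0^2)^2=W(E+\nu e_0^2\,\mathrm{Id})+\mu(1+\nu)(e_0^2)^2 .
\]
The cross-section therefore solves \eqref{law} with $e_0=e_0^1+\nu e_0^2>0$ and $c_0=\mu(1+\nu)(e_0^2)^2$, and the previous construction applies. The thickness depends on one variable only. A bound on its $W^{2,p}$ norm would thus give compactness in some $C^{1,\alpha}$, and by Lemma \ref{lwp} the solution could be continued as a smooth graph.
\end{proof}

\section{Appendix}\label{sec7}

The first lemma is the boundary Schauder estimate for the Stokes system \cite{GM}, applied to the velocity $\nabla^\perp U$.

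\begin{lemma}\label{schauder}
Let $\Omega'\subset B_1$ be the region on one side of a $C^{1,\alpha}$ graph through the origin, where $0<\alpha<1$. Let $U\in H^2(\Omega')$ be biharmonic, with $U=\nabla U=0$ on the graph. Then $\|D^2U\|_{C^{0,\alpha}(\Omega'\cap B_{1/2})}\le C\|D^2U\|_{L^2(\Omega')}$, where $C$ depends only on $\alpha$ and on the norm of the graph.
\end{lemma}

The next one collects Williams' expansion and Irwin's formula in our normalization; see \cite{G1,G2}.

\begin{lemma}\label{tip}
\leavevmode
\begin{enumerate}
\item Let $Z\in H^2(B_1)$ be even and biharmonic outside $S$, with $Z=\nabla Z=0$ on $S$. There is $K$, depending linearly on $Z$, with $|K|+\|Z-K\UI\|_{W^{2,8}(B_{1/2})}\le C\|Z\|_{H^2(B_1)}$. In particular $Z-K\UI\in C^{1,3/4}(B_{1/2})$.
\item If $\chi\in C_c^\infty(\R^2)$ equals $1$ near $0$, then $\J(K_1\UI+K_2\UII,\chi\mathbf e_1)=K_1^2+K_2^2$.
\item For a cracked configuration, $K(s)$ is continuous and \eqref{irwin} holds. Away from the tip, $D^2U^s$ is bounded locally uniformly in $s$.
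\end{enumerate}
\end{lemma}

The following continuity property goes back to Chambolle \cite{Ch}.

\begin{lemma}\label{cont}
Let $A_j$ and $A$ be vapor regions of profiles or of cracked configurations, with $d_H(A_j,A)\to0$. Then $\liminf_j\E(A_j)\ge\E(A)$. If the $A_j$ come from profiles, then $\E(A_j)\to\E(A)$ and $U_j\to U$ in $H^2$.
\end{lemma}

\begin{proof}
A smooth function vanishing near $A$ belongs to $H_{A_j}$ for large $j$. This gives the first assertion. For profiles, Lemma \ref{mono}(iii) bounds $U_j$ in $C^{1,1/2}$ near $A$. Every weak limit therefore vanishes on $A$ with its gradient, and so belongs to $H_A$. The conclusion follows from the uniform concavity of $I$.
\end{proof}

\begin{lemma}\label{lwp}
In two and in three dimensions, every smooth profile generates a unique maximal regular solution. If its lifespan is finite, then for no $\alpha\in(0,1)$ do the profiles stay in a compact set of embedded $C^{1,\alpha}$ profiles disjoint from the substrate.
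\end{lemma}

\begin{proof}
Write the profiles as normal graphs of a function $g$ over a smooth reference profile. The equation becomes
\[
\partial_tg=a(\cdot,g,Dg):D^2g+\mathcal B[g],
\]
where $a$ is smooth and positive definite. Pull the elastic problem back to the reference domain. Its coefficients depend smoothly on $g$ and $Dg$. By Schauder theory for systems in divergence form, $\mathcal B$ is then a smooth map from an open subset of $C^{j+1,\alpha}$ to $C^{j,\alpha}$ for every $j\ge0$. It is thus a term of first order. The theory of quasilinear parabolic equations \cite{Am} gives existence, uniqueness, and smoothness, with an existence time that is uniform on compact sets of $C^{1,\alpha}$ data.
\end{proof}

\end{document}
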